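# ON ISOGENY RELATIONS ALONG CURVES IN PRODUCTS OF MODULAR CURVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a polynomial bound for isogenies of prime degree, of the kind recently announced, implies the Zilber–Pink conjecture for every curve in $Y(1)^n$ defined over $\overline{\mathbb Q}$. Unconditionally, we show that unlikely isogeny relations on such a curve have almost prime degree.

*Mathematics Subject Classification.* Primary 11G18, Secondary 11G05, 14G35.

## 1. Introduction

Let $Y(1)$ be the $j$-line and let $\Phi_N$ be the modular polynomial of level $N$. A subvariety of $Y(1)^n$ is *special* if it is a component of a locus defined by equations $\Phi_N(x_i,x_k)=0$ with $i\ne k$, and equations $x_i=c$ with $c$ a CM $j$-invariant. Throughout, $C\subset Y(1)^n$ is an irreducible curve over $\overline{\mathbb Q}$ which lies in no proper special subvariety.

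The Zilber–Pink conjecture [16] predicts that only finitely many points of $C$ lie on special subvarieties of codimension at least $2$. Habegger and Pila [9] proved this when the degrees of the coordinate functions on $C$ satisfy an asymmetry condition. Daw and Orr [6] proved it when the closure of $C$ contains $(\infty,\dots,\infty)$, and Daw, Orr and Papas [7] treated further behaviour at the boundary.

This paper treats all curves, assuming one statement about the modular curves $X_0(p)$.

**Hypothesis U.** *There is a constant $c$ such that, if a non-CM elliptic curve over a number field $K$ has a $K$-rational isogeny of prime degree $p$, then $p\le c\,[K:\mathbb Q]^c$.*

**Theorem 1** (Zilber–Pink for curves). *Assume Hypothesis U. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.*

Hypothesis U is a polynomial form of Mazur's theorem [11], and is part of Serre's uniformity question [17]. According to [18, §1.4], Alpöge announced in December 2026 that the mod $p$ image of a non-CM curve over a field of degree $d$ contains $\mathrm{SL}_2(\mathbb F_p)$ for all
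$$p>2^{2^{2^{20}}}d^4 .$$
This implies Hypothesis U. The announcement gives formal statements and omits the proofs, so we keep it as a hypothesis. Our other theorems are unconditional.

To state them, call $P\in C(\overline{\mathbb Q})$ *exceptional of level $N$* if there are distinct two-element sets $\{i,i'\}$, $\{k,l\}$ and an integer $M\le N$ with
$$\Phi_N(x_i(P),x_{i'}(P))=\Phi_M(x_k(P),x_l(P))=0, \tag{1}$$
and none of the coordinates in (1) is CM. There are finitely many exceptional points of each level. By [1] and [9], they are the only remaining case of the conjecture.

Hypothesis U bounds the prime factors of $N$. It says nothing about their number or their exponents, whereas the method of [9] needs $N$ itself to be polynomially bounded in the degree of $P$. Our main result closes this gap.

**Theorem 2.** *There is a constant $A=A(C)$ with the following property. If $P$ is exceptional of level $N$ and $d=[\mathbb Q(P):\mathbb Q]$, then*
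$$N=N_0\,p_1\cdots p_r,\qquad N_0\le(2d)^A,\qquad r\le A,$$
*where the $p_i$ are primes.*

**Theorem 3.** *There is a constant $A'=A'(C)$ for which the following hold.*

(a) *Only finitely many points are exceptional of a level $N$ all of whose prime factors are less than $N^{1/A'}$. In particular, only finitely many have a level supported on a given finite set of primes.*

(b) *For every $X\ge2$, the levels of exceptional points which lie in $[(\log X)^3,X]$ are contained in at most $A'$ intervals of the form $[Y,Y^4]$.*

Iterating (b), the levels up to $X$ lie in $O(\log^*X)$ such intervals, where $\log^*$ is the iterated logarithm.

The proof compares two descriptions of the height $h$ of one of the coordinates of $P$. For each $e\mid N$, the places at which the subgroup of order $e$ of the isogeny kernel is of multiplicative type carry the share $1/\psi(e)$ of $h$, where $\psi(e)=e\prod_{p\mid e}(1+1/p)$. On the other hand, the two relations (1) force the local heights at the relevant places to take a bounded number of values, up to an error $O(\log N)$. This bound is independent of $d$. Thus the numbers $dh/\psi(e)$ are nearly combinations, with small integer coefficients, of boundedly many real numbers. If $N$ has many well spaced divisors, then $h$ is small, and an isogeny estimate bounds $N$.

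Chen [4] studied a relation between jacobians of modular curves because of its bearing on Serre's question. Theorem 1 goes in the opposite direction, from Serre's question to relations between jacobians. Consider a non-isotrivial one-parameter family over $\overline{\mathbb Q}$ of curves of genus $g$, whose generic jacobian is isogenous to a product of pairwise non-isogenous non-CM elliptic curves. Under Hypothesis U, only finitely many members have a jacobian of Picard number at least $g+2$.

## 2. Acknowledgements

The reduction in Section 3 is due to Habegger and Pila [9], [10]. Section 4 is a form of Runge's method on $X_0(N)$, in the spirit of Bilu and Parent [2]. Lemma 5.1 is a standard gap principle, and the sparseness of very good approximations by isogenies also plays a role in the work of Charles [3]. The new step is to use such a principle at the cusps of $C$ in place of the bound on the number of places that Runge's method usually requires.

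## 3. Reduction to a bound for the level

In this section we collect the results we need and show that exceptional points have small degree. Implied constants may depend on $C$. We write $h$ for the absolute logarithmic Weil height.

Let $E$, $E'$ be non-CM elliptic curves over a field of degree $d$, linked by a cyclic isogeny of degree $N$. Then $N$ is the least degree of an isogeny between them. By [8, Théorème 1.4] and [13],
$$N^{1/2}\ll d\,\bigl(h(j(E))+\log 2d\bigr), \tag{2}$$
$$|h(j(E))-h(j(E'))|\ll\log 2N, \tag{3}$$
with absolute constants. Inequality (3) also holds for CM curves.

**Lemma 3.1.** *On a small disc in $C(\mathbb C)$, choose holomorphic functions $\tau_i$ with $j(\tau_i)=x_i$. The $\tau_i$ for which $x_i$ is non-constant are algebraically independent over $\mathbb C$.*

*Proof.* Let there be $m$ of them. They satisfy no modular relation. By Ax–Schanuel for $j$ [15], the functions $\tau_i,j(\tau_i),j'(\tau_i),j''(\tau_i)$ generate a field of transcendence degree at least $3m+1$. The last three families contribute at most $2m+1$. ∎

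**Lemma 3.2.** *Suppose $\tau,\tau'$ lie in a fixed region $|\mathrm{Re}\,z|\le b$, $\mathrm{Im}\,z\ge1/b$, and $\Phi_N(j(\tau),j(\tau'))=0$. Then $\tau'=g\tau$ for an integer matrix $g$ of determinant $N$ with entries $O_b(N^2)$.*

*Proof.* There is an integer matrix $g=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}$ of determinant $N$ with $\tau'=g\tau$. If $\gamma=0$, then $|\alpha|,|\delta|\le N$, and real parts give $\beta\ll N$.

If $\gamma\ne0$, then $\mathrm{Im}\,\tau\cdot\mathrm{Im}\,\tau'\le N$. Hence $|\gamma\tau+\delta|^2=N\,\mathrm{Im}\,\tau/\mathrm{Im}\,\tau'\ll N^2$ and $|\alpha\tau+\beta|=|\tau'||\gamma\tau+\delta|\ll N^2$. Take imaginary parts and then real parts. ∎

**Proposition 3.3** (Habegger–Pila). *If $P$ is exceptional of level $N$, then $[\mathbb Q(P):\mathbb Q]\ll_\varepsilon N^\varepsilon$.*

*Proof.* Fix the indices in (1). Let $\mathcal F$ be the half-open standard fundamental domain, and put
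$$\mathcal Z=\{(g,g',\tau)\in\mathrm{GL}_2^+(\mathbb R)^2\times\mathcal F^n: j(\tau)\in C,\ \tau_{i'}=g\tau_i,\ \tau_l=g'\tau_k\}.$$
This set is definable in $\mathbb R_{\mathrm{an},\exp}$ by [14]. The conjugates of $P$ over a field of definition of $C$ give $\gg[\mathbb Q(P):\mathbb Q]$ points of $\mathcal Z$ with distinct $\tau$. By Lemma 3.2, we may take $g,g'$ integral of height $O(N^2)$ at these points.

Suppose the bound fails. By the semi-rational counting theorem [10, Corollary 7.2], $\mathcal Z$ then contains a continuous path along which $(g,g')$ is semialgebraic and $\tau$ is non-constant.

For fixed $(g,g')$, the two equations have codimension $2$ in the space of the non-constant $\tau_i$. Indeed, they could fail to do so only by forcing an isogeny between two constant coordinates, and $C$ would then lie in a proper special subvariety. Along the path, $(g,g')$ stays in a complex algebraic set of dimension at most $1$. So the non-constant $\tau_i$ satisfy a non-zero polynomial equation at uncountably many points, and hence on a branch of $j^{-1}(C)$. This contradicts Lemma 3.1. ∎

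## 4. A relation between local heights

In this section we determine how the height of an elliptic curve with a cyclic isogeny is shared among the places.

Let $K$ be a number field of degree $d$. Let $E/K$ be an elliptic curve with a Galois-stable cyclic subgroup $\mathcal C$ of order $N$. For $m\mid N$, let $E_m$ be the quotient of $E$ by the subgroup of order $m$ in $\mathcal C$. Put $h=h(j(E))$.

Let $\sigma$ run over the embeddings $K\to\mathbb C_v$, for all places $v$ of $\mathbb Q$.

- If $v$ is finite and $|\sigma j(E)|\le1$, put $\lambda_\sigma(E)=0$ and $a_\sigma=1$.
- Otherwise write $E^\sigma=\mathbb C_v^\times/q^{\mathbb Z}$ with $|q|<1$, taking $q=e^{2\pi i\tau}$ with $\tau\in\mathcal F$ if $v=\infty$. Put $\lambda_\sigma(E)=-\log|q|$, and let $a_\sigma$ be the number of points of $\mathcal C$ represented by roots of unity.

Then $\lambda_\sigma(E)=\log^+|\sigma j(E)|$, with an error $O(1)$ if $v=\infty$. Hence
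$$\frac1d\sum_\sigma\lambda_\sigma(E)=h+O(1).$$

**Lemma 4.1.** *Let $m\mid N$, $a=\gcd(a_\sigma,m)$ and $b=m/a$. Then*
$$\lambda_\sigma(E_m)=\frac{a^2}{m}\,\lambda_\sigma(E),$$
*exactly if $v$ is finite, and with error $O(m)$ if $v=\infty$. If $v$ is finite and $\lambda_\sigma(E)>0$, the Tate parameters satisfy $q(E_m)^b=q(E)^a$.*

*Proof.* Potentially good reduction is preserved by isogeny, so assume $E^\sigma=\mathbb C_v^\times/q^{\mathbb Z}$. The quotient by $\mu_a$ is $\mathbb C_v^\times/q^{a\mathbb Z}$. The remaining kernel has order $b$ and contains no non-trivial root of unity. So $E_m^\sigma=\mathbb C_v^\times/q'^{\mathbb Z}$ with $q'^b=q^a$. This settles the finite places.

If $v=\infty$, the period belonging to $q'$ has imaginary part $y'\ge\sqrt3/(2m)$. Its representative in $\mathcal F$ has imaginary part between $y'$ and $\max(y',1/y')$. ∎

For $e\mid N$, define
$$Z_e=\frac1d\sum_{\sigma:\ e\mid a_\sigma}\lambda_\sigma(E).$$

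**Proposition 4.2.** *We have $Z_e=h/\psi(e)+O(1)$, with an absolute constant.*

*Proof.* Sum Lemma 4.1 over $\sigma$, multiply by $m$, and use (3). This gives
$$\frac1d\sum_\sigma\gcd(a_\sigma,m)^2\lambda_\sigma(E)=mh+O(m^2).$$
Let $J_2=\varphi\psi$ be Jordan's totient, so that $\sum_{e\mid a}J_2(e)=a^2$. The left side equals $\sum_{e\mid m}J_2(e)Z_e$. Möbius inversion yields $J_2(e)Z_e=\varphi(e)h+O(e^2)$. Finally, $J_2(e)\gg e^2$. ∎

## 5. Zeros of integer combinations of power series

In this section we show that small zeros of integer combinations of fixed power series occur at boundedly many scales. The field $\mathbb C_v$ is fixed, and $\|\cdot\|$ is the maximum norm on $\mathbb Z^r$.

**Lemma 5.1.** *Let $a:\mathbb Z^r\to\mathbb C_v$ be additive and let $H\ge2$. There is a set of at most $r$ real numbers such that $\log|a(u)|$ is within $O_r(\log H)$ of this set whenever $\|u\|\le H$ and $a(u)\neq0$.*

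*Proof.* List the vectors with $\|u\|\le H$ in order of increasing $|a(u)|$. Mark each one which is not in the rational span of its predecessors. At most $r$ are marked.

Given $u\ne0$, let $u'$ be the last marked vector listed no later than $u$. Then $u$ is a combination of $u'$ and the earlier marked vectors. By Cramer's rule the coefficients are quotients of integers of size at most $r!\,H^r$, so their absolute values in $\mathbb C_v$ are at most $r!\,H^r$. Therefore
$$|a(u')|\le|a(u)|\le r\cdot r!\,H^r\,|a(u')|.$$
Take the numbers $\log|a(u')|$ with $u'$ marked and $a(u')\ne0$. ∎

**Lemma 5.2.** *Let $f_1,\dots,f_r\in\mathbb C_v[[t]]$ converge near $0$. There are constants $\eta,s,c>0$ such that, for every $H\ge2$, some set $\Sigma$ of at most $s$ real numbers has the following property. If $u\in\mathbb Z^r$, $\|u\|\le H$, the series $f=\sum u_if_i$ is non-zero, and $f(t_0)=0$ with $0<|t_0|<\eta$, then $\log|t_0|$ is within $c\log H$ of $\Sigma$.*

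*Proof.* Write $f=\sum a_i(f)t^i$. Choose $J\ge1$ such that $f\mapsto(a_0,\dots,a_J)$ is injective on the $\mathbb C_v$-span of the $f_i$. As this span has finite dimension,
$$\Bigl|\sum_{i>J}a_it^i\Bigr|\ll|t|^{J+1}\max_{i\le J}|a_i|$$
uniformly on it, for small $t$.

If $\eta$ is small, this tail at $t_0$ is at most half of $\mu=\max_{i\le J}|a_it_0^i|$, and $\mu>0$. Since $f(t_0)=0$, two different terms with indices $i,i'\le J$ have size between $\mu/(2J)$ and $\mu$. Thus
$$(i-i')\log|t_0|=\log|a_{i'}|-\log|a_i|+O(1).$$
Each of $a_0,\dots,a_J$ is additive in $u$, so Lemma 5.1 applies. ∎

## 6. Depths at a cusp

In this section we apply Lemma 5.2 to exceptional points. We fix the indices in (1) and renumber so that $\{i,i'\}=\{1,2\}$. Put $I=\{1,2,k,l\}$, a set with three or four elements. *We assume throughout the section that $x_i$ is non-constant for all $i\in I$.*

For an exceptional point $P$ of level $N$, let $E$ be a curve over $K=\mathbb Q(P)$ with $j(E)=x_1(P)$. It has a cyclic subgroup $\mathcal C$ of order $N$ with $j(E/\mathcal C)=x_2(P)$. Since $E$ is non-CM, $\mathcal C$ is unique, and hence Galois-stable. We use the notation of Section 4.

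**Proposition 6.1.** *Let $v$ be a place of $\mathbb Q$. There are constants $s,c$ such that, for every $X\ge2$, some set $\Sigma_{v,X}$ of at most $s$ real numbers has the following property. For every exceptional point of level $N\le X$ and every $\sigma:K\to\mathbb C_v$, the number $\lambda_\sigma(E)$ is within $c\log X$ of $\Sigma_{v,X}$.*

*Proof.* The point $\sigma P$ lies on one of the finitely many conjugates of $C$, all of which satisfy our assumptions. We treat them separately and drop $\sigma$ from the notation.

We put $0$ in $\Sigma_{v,X}$, so we may assume that $|x_1(P)|$ is large. Then $P$ lifts to an arbitrarily small disc about one of the finitely many poles $Q$ of $x_1$ on the smooth projective model of $C$. Let $t$ be an algebraic local parameter at $Q$. We may replace it by a root or a scalar multiple. Let $t_0\ne0$ be its value at $P$, and let $\kappa_i\ge0$ be the order of the pole of $x_i$ in $t$. Then $\kappa_1>0$ and
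$$\lambda_\sigma(E)=-\kappa_1\log|t_0|+O(1).$$
By Lemma 5.2, it suffices to show that $t_0$ is a zero of a non-zero integer combination of a fixed finite set of convergent series, with coefficients $X^{O(1)}$. There are three cases.

*Case 1: $v=\infty$.* Put $z=(2\pi i)^{-1}\log t$, with $|\mathrm{Re}\,z|\le1/2$. After replacing $t$ by its sixth root, there are convergent series $\phi_i$ such that
$$\tau_i=\kappa_iz+\phi_i(t)\quad\text{satisfies}\quad j(\tau_i)=x_i\qquad(i\in I).$$
These $\tau_i$ lie in a fixed region as in Lemma 3.2. So at $P$ we have $\tau_2=g\tau_1$ and $\tau_l=g'\tau_k$, where $g,g'$ are non-singular integer matrices with entries $O(X^2)$.

Clear denominators in these two equations and substitute $\kappa_iZ+W_i$ for $\tau_i$, where $Z$ and the $W_i$ are indeterminates. We obtain $G,G'\in\mathbb Z[Z,W]$ of degree at most $2$. They are irreducible over $\mathbb Q$, since $g,g'$ are non-singular. They are not proportional, since they involve different pairs of the $W_i$.

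If one of them does not involve $Z$, call it $R$. Otherwise let $R$ be their resultant with respect to $Z$. In both cases $R\in\mathbb Z[W]$ is non-zero, has bounded degree and coefficients $X^{O(1)}$, and satisfies $R(\phi(t_0))=0$.

Replacing $W$ by $W+y\kappa$ has the same effect on $G$ and $G'$ as replacing $Z$ by $Z+y$. Resultants are invariant under translation, so $R(W+y\kappa)=R(W)$. Hence $R(\phi(t))=R(\tau)$, and this is not identically zero by Lemma 3.1. The fixed series are the monomials of bounded degree in the $\phi_i$.

*Case 2: $v=\ell$ is finite and $|x_k(P)|\le1$.* Then $|x_l(P)|\le1$ too. As the disc is small, $x_k$ and $x_l$ are regular at $Q$, with integral values.

Lift these two functions to a fine modular curve of level $3$ or $4$ prime to $\ell$, taking a root of $t$ if necessary, and rescale $t$. We obtain elliptic schemes $\mathcal E,\mathcal E'$ with invariants $x_k,x_l$ over $\mathcal R=\mathcal O\langle t\rangle$, where $\mathcal O$ is the ring of integers of a finite extension of $\mathbb Q_\ell$. By rescaling we arrange that both are constant modulo $\ell^2$, with reductions $E_0,E_0'$ over $\mathcal O/\ell^2$.

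Let $\Lambda$ be the union of the groups $\mathrm{Hom}_{\mathcal O'/\ell^2}(E_0,E_0')$ over the finite extensions $\mathcal O'$ of $\mathcal O$. It embeds in the corresponding group over $\overline{\mathbb F}_\ell$. So it is a lattice of rank at most $4$, on which the degree is a positive definite quadratic form. After enlarging $\mathcal O$, all of $\Lambda$ is defined over $\mathcal O/\ell^2$.

By Serre–Tate and Grothendieck–Messing theory [12], each $\theta\in\Lambda$ induces a map
$$H^1_{\mathrm{dR}}(\mathcal E'/\mathcal R)\to H^1_{\mathrm{dR}}(\mathcal E/\mathcal R).$$
This map is additive in $\theta$ and compatible with base change, and $\theta$ lifts exactly where it preserves the Hodge filtrations. In fixed bases, the obstruction is a series $f_\theta\in\mathcal R$, additive in $\theta$.

The isogeny of degree $M$ at $P$ reduces to some $\theta\ne0$ with $f_\theta(t_0)=0$. Its coordinates in a fixed basis of $\Lambda$ are $O(X^{1/2})$. If $f_\theta$ were zero, then $\theta$ would lift over $\mathcal R$, and $x_k,x_l$ would satisfy a modular equation on $C$. So $f_\theta\ne0$.

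*Case 3: $v$ is finite and $|x_k(P)|>1$.* Now $|x_i(P)|>1$ for all $i\in I$. As the disc is small, $|x_i|>1$ throughout it. The Tate parameters are therefore analytic functions $q_i=t^{\kappa_i}w_i(t)$, with $w_i(0)\ne0$. Fix a branch of the logarithm on $\mathbb C_v^\times$ and put $\phi_i=\log w_i$, a convergent series.

By Lemma 4.1, at $P$ we have relations $q_1^a=q_2^b$ and $q_k^{a'}=q_l^{b'}$, with positive exponents at most $X$. Their exponent vectors in $\mathbb Z^I$ are linearly independent. Some integer combination $u\ne0$ of these vectors has $\sum u_i\kappa_i=0$ and $\|u\|\ll X^2$. Taking logarithms gives $\sum u_i\phi_i(t_0)=0$.

Suppose that $\sum u_i\phi_i$ is identically zero. Choose a field isomorphism $\mathbb C_v\cong\mathbb C$, and regard
$$L_i=\kappa_i\log t+\phi_i$$
as an element of the differential field $\mathbb C((t))(\log t)$. This field also contains the functions $\tau_i$ of Case 1 for the resulting complex curve, after taking a root of $t$.

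The Schwarzian derivative of $\log q$ with respect to $j$ is a rational function of $j$ with rational coefficients, by an identity of formal $q$-series. Hence $L_i$ and $\tau_i$ have the same Schwarzian derivative. It follows that $L_i=\gamma_i\tau_i$ for some $\gamma_i\in\mathrm{PGL}_2(\mathbb C)$. The equation $\sum u_i\,\gamma_i\tau_i=0$ then contradicts Lemma 3.1. ∎

Only finitely many places need to be treated in this way.

**Lemma 6.2.** *There is a finite set $S$ of places of $\mathbb Q$, containing $\infty$ and depending only on $C$, such that*
$$\frac1d\sum_{v\notin S}\ \sum_{\sigma:K\to\mathbb C_v}\lambda_\sigma(E)\ll1+\frac{h}{\sqrt N}.$$

*Proof.* Let $f(x_1,x_2)=0$ be an irreducible equation for the projection of $C$. Choose $S$ so that the non-zero coefficients of $f$ and of its conjugates are units outside $S$.

Suppose $v\notin S$ and $\lambda_\sigma(E)>0$. Two different monomials of $f$ have the same absolute value at $\sigma P$. So the positive number
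$$\lambda_\sigma(E_N)/\lambda_\sigma(E)=a_\sigma^2/N$$
belongs to a finite set depending only on $f$. Thus $a_\sigma$ takes $O(1)$ values, each $\gg\sqrt N$. The embeddings with a given value $a$ contribute at most $Z_a$, and $Z_a\le h/a+O(1)$ by Proposition 4.2. ∎

## 7. Divisors of the level

In this section we prove Theorem 2. There are finitely many choices of indices in (1), so we fix one.

**Lemma 7.1.** *If one of the coordinates in (1) is constant on $C$, then $N\ll d^3$.*

*Proof.* Neither relation can join two constant coordinates. So a non-constant coordinate of $P$ is linked to a fixed algebraic number by an isogeny of degree at most $N$. By (3), it has height $O(\log2N)$. Heights of non-constant functions on a curve are comparable, so all coordinates of $P$ have height $O(\log 2N)$. Now apply (2). ∎

We now adopt the assumptions and notation of Section 6. Let $y_1,\dots,y_s$ be the elements of the sets $\Sigma_{v,2N}$ for $v\in S$, with repetitions if necessary so that $s\ge1$ depends only on $C$. Put
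$$U=s!\,(|S|d)^s,\qquad B=4U.$$

**Proposition 7.2.** *Suppose there is a chain $e_0\mid e_1\mid\dots\mid e_s\mid N$ with $e_{i+1}/e_i\ge B$ and $e_s\le N^{1/8}$. Then $N\ll d^{5s+5}$.*

*Proof.* There are $|S|d$ embeddings above $S$. By Proposition 6.1 and Lemma 6.2, for every $e\mid N$ we have
$$dZ_e=\sum_{m=1}^s n_m(e)\,y_m+O\Bigl(d\log2N+\frac{dh}{\sqrt N}\Bigr),$$
with integers $0\le n_m(e)\le|S|d$.

The $s+1$ vectors $n(e_i)\in\mathbb Z^s$ satisfy a non-trivial relation $\sum u_in(e_i)=0$, with integers $|u_i|\le U$. This relation eliminates the $y_m$. Proposition 4.2 then gives
$$h\,\Bigl|\sum_{i=0}^s\frac{u_i}{\psi(e_i)}\Bigr|\ll U\Bigl(\log2N+\frac h{\sqrt N}\Bigr).$$

We have $\psi(e_{i+1})\ge B\,\psi(e_i)$, so the first non-zero term dominates the sum on the left. That sum therefore has absolute value at least $1/(2\psi(e_s))$. Since $\psi(e_s)\le e_s^2\le N^{1/4}$,
$$h\ll UN^{1/4}\log2N+UN^{-1/4}h.$$
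Hence either $N\ll U^4$ or $h\ll UN^{1/4}\log2N$. In the second case, (2) gives $N^{1/4}\ll dU\log(2dN)$. In both cases $N\ll(dU)^5\ll d^{5s+5}$. ∎

*Proof of Theorem 2.* If $N$ is bounded by a fixed power of $2d$, take $N_0=N$ and $r=0$. By Lemma 7.1 and Proposition 7.2, we may therefore assume that $N\ge B^{16s}$ and that no chain as in Proposition 7.2 exists. Write $N=N_0N_1$, where the primes dividing $N_0$ are at most $B$ and those dividing $N_1$ exceed $B$.

Suppose $N_0\ge B^{2s}$. Start with $e_0=1$, and form each ratio $e_{i+1}/e_i$ by multiplying unused prime factors of $N_0$ until the product first reaches $B$. Each ratio is less than $B^2$, so this can be done $s$ times. We get a chain with $e_s<B^{2s}\le N^{1/8}$, a contradiction.

Suppose $N_1$ has at least $8s$ prime factors, counted with multiplicity. The $s$ smallest have product at most $N^{1/8}$, and their partial products form a chain. This is again a contradiction.

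So $N_0<B^{2s}\ll d^{2s^2}$, and $N_1$ has fewer than $8s$ prime factors. ∎

## 8. Finiteness

In this section we deduce Theorems 1 and 3.

*Proof of Theorem 1.* A point on a special subvariety of codimension at least $2$ is of one of three kinds:

- it has two CM coordinates;
- it has a CM coordinate and satisfies a modular relation;
- it is exceptional.

Points of the first kind are finite in number by André [1]. The same holds for the second kind by [9, Theorem 2], which applies to every curve $C$ as in Section 1.

Let $P$ be exceptional of level $N=N_0p_1\cdots p_r$, as in Theorem 2. As observed in Section 6, the kernel of the isogeny of degree $N$ is defined over $\mathbb Q(P)$. So are its subgroups of order $p_i$. Hypothesis U gives $p_i\le cd^c$, whence
$$N\ll d^{A(1+c)}.$$
By Proposition 3.3, $d\ll_\varepsilon N^\varepsilon$ for every $\varepsilon>0$. So $N$ is bounded. ∎

*Proof of Theorem 3.* (a) By Proposition 3.3, $N_0\le(2d)^A\le N^{1/2}$ once $N$ is large. Then some $p_i$ is at least $N^{1/(2A)}$.

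(b) Any finite set of levels can be covered by increasing $A'$, so we may assume $N$ is large. Then $d\le N^{1/20}$ by Proposition 3.3. By Lemma 7.1, no coordinate in (1) is constant, and Section 6 applies.

Inequality (2) gives $h\gg N^{9/20}$. For an upper bound, $\Phi_N$ has degree $\psi(N)$ in each variable and logarithmic height $O(\psi(N)\log2N)$ by [5]. Its resultant with the polynomial $f$ of Lemma 6.2 is non-zero and vanishes at $x_1(P)$. Hence $h\ll\psi(N)\log2N$.

By Lemma 6.2, the places in $S$ carry at least half of $h$. So some embedding $\sigma$ above $S$ satisfies $h\ll\lambda_\sigma(E)\ll dh$, and therefore
$$N^{2/5}\le\lambda_\sigma(E)\le N^{11/10}.$$
If $(\log X)^3\le N\le X$, then $\lambda_\sigma(E)\ge(\log X)^{6/5}$. By Proposition 6.1, $\lambda_\sigma(E)$ is then within a factor $2$ of one of the boundedly many elements $y$ of $\bigcup_{v\in S}\Sigma_{v,X}$. Thus
$$(y/2)^{10/11}\le N\le(2y)^{5/2},$$
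and this range lies in an interval $[Y,Y^4]$. ∎

## 9. Conclusions

We have not proved Theorem 1 independently of Hypothesis U. The obstruction is visible at prime level, where $X_0(p)$ has only two cusps and Proposition 4.2 supplies too few equations. Uniformity for each fixed degree, which [18] deduces from the Bombieri–Lang conjecture, does not suffice for our argument, because Proposition 3.3 allows the degree to grow with the level.

Theorem 2 is a statement about points on a fixed curve. It would be interesting to know whether Hypothesis U implies a polynomial bound for all cyclic isogenies of non-CM elliptic curves. By [10], such a bound is the natural input for subvarieties of $Y(1)^n$ of any dimension. Our method does not reach them, since Lemma 5.2 uses the fact that the boundary of $C$ is a finite set.

## References

[1] Y. André. Finitude des couples d'invariants modulaires singuliers sur une courbe algébrique plane non modulaire. *J. Reine Angew. Math.*, 505:203–208, 1998.

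[2] Yu. Bilu and P. Parent. Serre's uniformity problem in the split Cartan case. *Ann. of Math.*, 173:569–584, 2011.

[3] F. Charles. Exceptional isogenies between reductions of pairs of elliptic curves. *Duke Math. J.*, 167:2039–2072, 2018.

[4] I. Chen. On relations between jacobians of certain modular curves. *J. Algebra*, 231:414–448, 2000.

[5] P. Cohen. On the coefficients of the transformation polynomials for the elliptic modular function. *Math. Proc. Cambridge Philos. Soc.*, 95:389–402, 1984.

[6] C. Daw and M. Orr. Zilber–Pink in a product of modular curves assuming multiplicative degeneration. *Duke Math. J.*, 2025.

[7] C. Daw, M. Orr and G. Papas. Some new cases of Zilber–Pink in $Y(1)^3$. Preprint, 2025.

[8] É. Gaudron and G. Rémond. Théorème des périodes et degrés minimaux d'isogénies. *Comment. Math. Helv.*, 89:343–403, 2014.

[9] P. Habegger and J. Pila. Some unlikely intersections beyond André–Oort. *Compos. Math.*, 148:1–27, 2012.

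[10] P. Habegger and J. Pila. O-minimality and certain atypical intersections. *Ann. Sci. Éc. Norm. Supér.*, 49:813–858, 2016.

[11] B. Mazur. Rational isogenies of prime degree. *Invent. Math.*, 44:129–162, 1978.

[12] W. Messing. *The Crystals Associated to Barsotti–Tate Groups*. Lecture Notes in Mathematics 264. Springer-Verlag, 1972.

[13] F. Pazuki. Modular invariants and isogenies. *Int. J. Number Theory*, 15:569–584, 2019.

[14] Y. Peterzil and S. Starchenko. Uniform definability of the Weierstrass $\wp$ functions and generalized tori of dimension one. *Selecta Math.*, 10:525–550, 2004.

[15] J. Pila and J. Tsimerman. Ax–Schanuel for the $j$-function. *Duke Math. J.*, 165:2587–2605, 2016.

[16] R. Pink. A common generalization of the conjectures of André–Oort, Manin–Mumford, and Mordell–Lang. Preprint, 2005.

[17] J.-P. Serre. Propriétés galoisiennes des points d'ordre fini des courbes elliptiques. *Invent. Math.*, 15:259–331, 1972.

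[18] G. C. Turcas. On Serre's uniformity question and the Bombieri–Lang conjecture. arXiv:2612.13015, 2026.
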